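# Deterministic Dynamic Edge Coloring with Δ + polylog n Colors via Nibble and Absorption

Claude

*Autonomous unpublished manuscript*

**Abstract.** An online algorithm that may not recolor edges needs $\Delta+\Omega(\sqrt\Delta)$ colors on graphs of maximum degree $\Delta$. Allowing a few recolorings per update has not so far helped to pass this barrier. With $\Delta+C$ colors, the known recourse bounds for general graphs are polynomial in $\Delta/C$, even with randomization.

We remove this dependence once $C$ is polylogarithmic. For every $\Delta$, we give a deterministic algorithm that maintains a $(\Delta+\mathrm{polylog}\,n)$-edge-coloring of a fully dynamic $n$-vertex simple graph with $\mathrm{polylog}\,n$ amortized recourse.

The algorithm colors most edges by the Nibble Method. It passes the remaining errors to a switching network embedded in the graph itself, where they cancel.

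## 1 Introduction

By Vizing's theorem [24], every simple graph of maximum degree $\Delta$ has a proper edge coloring with $\Delta+1$ colors. We ask how close to this bound one can stay when the graph changes and the coloring must change little.

**Online edge coloring.** Bar-Noy, Motwani and Naor [1] conjectured that $(1+o(1))\Delta$ colors suffice when edges arrive one by one, colors are irrevocable, and $\Delta=\omega(\log n)$. Bhattacharya, Grandoni and Wajc [6] proved this for random arrival orders. Blikstad, Svensson, Vintan and Wajc proved it in general [7], and later deterministically [8]. In this model $\Delta+\Omega(\sqrt\Delta)$ colors are necessary [11].

**Dynamic edge coloring with recourse.** Here a simple graph on $n$ vertices starts empty and undergoes edge insertions and deletions. Its degrees never exceed a known bound $\Delta$. The algorithm keeps a proper coloring, and its *recourse* is the number of recolorings.

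With $(1+\epsilon)\Delta$ colors and $\Delta$ large enough, Duan, He and Zhang [13] obtained recourse $\mathrm{poly}(\log n,1/\epsilon)$. This was improved in [6] to $\mathrm{poly}(1/\epsilon)$ in expectation against an oblivious adversary. The latter bound now holds for update time as well [5], for all $\Delta\ge\tilde\Theta(\epsilon^{-2})$ [15]. Multi-step Vizing chains give recourse $O(\Delta^7\log n)$ with $\Delta+1$ colors [2, 10], and $O(\epsilon^{-4}\log n)$ with $(1+\epsilon)\Delta$ colors [3]. See [21] for a recent survey and for large palettes.

To have polylogarithmic recourse, all of these need $\Delta/\mathrm{polylog}\,n$ extra colors. This is unavoidable for any method that extends arbitrary partial colorings: adding one edge to a $(\Delta+C)$-coloring can force $\Omega(\Delta/C)$ recolorings [9]. We show that an algorithm can stay away from such colorings.

> **Theorem 1.1.** There is an absolute constant $c$ such that, for all $n$ and $\Delta$, a deterministic algorithm maintains a proper $(\Delta+O(\log^c n))$-edge-coloring of a fully dynamic simple graph, with $O(T\log^c n)$ recolorings during the first $T$ updates, for every $T$.

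The theorem concerns recourse only, and we claim no bound on update time. The exponent $c$ is large, and we do not reach $\Delta+1$ colors.

### 1.1 Our Techniques

**Nibble and absorption.** As in [6], the nibble colors all but an $\epsilon$ fraction of the edges with recourse $\mathrm{poly}(1/\epsilon)$, so we can afford $\epsilon=1/\mathrm{polylog}\,n$. Recursing on the rest would multiply the recourse at every level. We instead finish in one step, using absorption, which is how the nibble is completed in design theory [12, 19].

Each vertex sets aside some *helper* edges, which receive whatever colors the vertex is missing at the end. This creates errors at their other endpoints. Inside each expander of the graph we embed a network of two-colored paths that cancels these errors, provided that they nearly sum to zero in each color.

**Balancing.** The nibble meets this condition only up to a small relative error. We therefore give each edge left by the nibble a choice of two colors. Making these choices is an orientation problem on a contracted graph, and it reduces the error to an additive polylogarithm.

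**Determinism.** The algorithm is a sequence of steps, each depending only on earlier ones. We maintain each random step by resampling. Its total cost has an exponential tail, so one choice of random bits works for all update sequences.

### 1.2 Further Related Work

Lemma 2.1 is a variant of Moser–Tardos resampling [20]. Paying for an adaptive adversary through the description length of its updates is an idea from the dynamic local lemma of Haeupler et al. [17]. Lemma 4.1 is a dynamic form of known results on pseudorandom hypergraph matchings [14, 18], and its recourse analysis follows [6]. The levels in Lemma 2.5 are standard (see [4]), and expanders were used for dynamic orientations in [16]. Building one absorber for all leftovers out of small overlapping parts follows [12, 19].

## 2 Setup and Tools

**Parameters.** We assume $n$ is large and $\Delta<n$, and let $\ell=\lceil\log_2n\rceil$. Put
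$$k=\ell^3,\qquad\phi=\ell^{-3},\qquad\theta=\ell^{-2},\qquad L=\ell^8,\qquad J=100\ell,$$
and let $\kappa\in[\ell^5,2\ell^5]$ be a power of two. The notation $\tilde O$ hides powers of $\ell$ whose exponents do **not** depend on the choices that follow. The word "polylog" allows such dependence. Let $Q$ be a power of $\ell$ much larger than every factor hidden by $\tilde O$, and put
$$\sigma=Q^{-5},\qquad\tau=\sigma/Q^2,\qquad\gamma=Q\sigma^2=\tau/Q^2,\qquad\epsilon=\sigma^{10}.$$
Finally choose
$$1/\epsilon\ll1/\eta\ll\Lambda_0\ll g\ll1/\zeta\ll K\ll\Lambda_1\ll d\ll\Lambda_2\ll\Lambda_3\ll D\ll C,$$
where each is roughly a sufficiently large constant power of the previous one, and $g$ is a power of two. We use $q$ colors, where $q\in[\Delta+C,\Delta+2C]$ is a multiple of $g^2$.

**Padding.** We attach pendant edges, ending at new *leaves*, so that every original vertex has degree exactly $q$. A *slot* is a pair $(v,\alpha)$ of an original vertex and a color. Leaves have no slots, and any mention of one is to be ignored. Edges and slots are *resources*. The *triple* of an edge $e=uv$ and a color $\alpha$ is $\{e,(u,\alpha),(v,\alpha)\}$.

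**Stability.** Everything we maintain is a deterministic function of the updates so far. It is *stable* if its total change over the first $T$ updates, including initialization, is at most $T\cdot\mathrm{polylog}\,n+\mathrm{poly}(n)$. We measure sets by symmetric difference, vectors in $\ell_1$, and distributions in total variation. A stable real vector has a stable integer rounding with error at most 1: round a coordinate afresh whenever its error exceeds 1.

### 2.1 Four Tools

The proofs for this subsection are in Appendix C.

Consider $\mathrm{poly}(n)$ independent variables $\xi_i$ with finite distributions $\mu_i$. A *scope* of an event $B$ is a choice of sets $A_i$ such that $\{(i,\xi_i):\xi_i\in A_i\}$ determines $B$. Its *weight* is $w(B)=\sum_i\mu_i(A_i)$. Each event that we wish to avoid has a *rank* $b\ge1$, and at any time there are $n^{O(b)}$ events of rank $b$. The rank is 1 unless stated otherwise. An event is *negligible* if
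$$\Pr[B]\le\exp(-b\ell^2-w(B)/P)$$
for a fixed polylogarithmic $P$.

**Lemma 2.1 (Resampling).** Suppose the updates determine the distributions and a family of negligible events at each time. Then we can maintain values avoiding all current events, with at most $4V+(T+1)\,\mathrm{polylog}\,n$ changes of value. Here $V$ is the total change of the distributions, and creating or removing a variable counts as at most 1.

The family of events may change arbitrarily between updates. We say that we *enforce* an estimate when we obtain it from this lemma.

**Fact 2.2.** Let $1/\delta\ge1$ be polylogarithmic. The following can be enforced at rank $b$.

1. If $X=\sum_if_i(\xi_i)$ with $0\le f_i\le M$, then $X=(1\pm\delta)\mathbb EX\pm O(M\ell^3b/\delta)$.
2. Let $X\ge0$ be an integer that each variable changes by at most $c$, such that $X\ge s$ can always be certified by $rs$ variables. If $c,r$ are polylogarithmic, $N\ge\mathbb EX$, and $X$ has a scope of weight $(N+1)\,\mathrm{polylog}\,n$, then $X=\mathbb EX\pm(\delta N+c^2r\ell^3b/\delta)$.

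Estimates for counts extend to sums with weights in $[0,M]$, by applying them to each level set of the weights. Additive errors are then multiplied by $M$. We use this without comment.

**Lemma 2.3 (Packing).** Each of several objects has a distribution on *placements*, which are sets of at most $r$ resources. Some placements are forbidden. Suppose that the expected number of objects using any resource, and each object's probability of a forbidden placement, are at most $\lambda\le(kr)^{-3}$, where $1/\lambda$ is polylogarithmic. Each object draws $k$ independent *options*. It takes the first that is not forbidden and meets no option of another object. Then:

1. An object fails to find such an option with probability $e^{-\Omega(k)}$.
2. Let $\mathcal F$ be a set of non-forbidden (object, placement) pairs of total probability $m$. The number of them taken is $(1\pm O(k^2r\lambda))m\pm O(r^2\ell^3b/\lambda)$, except with probability $e^{-\Omega(\ell^3b)}$.

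If each distribution is uniform on a list of polylogarithmic size, both conclusions can be enforced.

For a vertex set $S$, let $\partial S$ be the set of edges leaving it, and let its volume be the sum of its degrees. The *conductance* is the minimum of $|\partial S|/\mathrm{vol}(S)$ over nonempty sets with at most half the volume.

**Lemma 2.4 (Orientation).** A multigraph with $\mathrm{poly}(n)$ edges and conductance at least $1/P$ has integer targets $t(v)$. Call $t(v)-\deg(v)/2$ the *excess* of $v$. Suppose every set $S$ has total excess at most $|\partial S|/4$ in absolute value. Then any orientation can be turned into one with in-degrees $t$ by reversing $O(P\ell)\sum_v|\mathrm{indeg}(v)-t(v)|$ edges.

**Lemma 2.5 (Pieces).** Let $D'\ge1$. The edges of a stable multigraph with $\mathrm{poly}(n)$ edges have a stable partition into *pieces* and *loose* edges, such that:

- each piece has conductance at least $\phi$ and minimum degree at least $D'$, and it only loses edges after its creation;
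- each loose edge is owned by one endpoint, and there are none if $D'=1$;
- each vertex lies in $O(\ell)$ pieces and owns $O(\ell D')$ edges.

### 2.2 Sides, Homes and Bins

Give each original vertex a *side*, 0 or 1. Move a vertex whenever more than $2q/3$ of its original neighbors share its side. A move removes at least $q/3$ same-side edges, so there are $O(T/q)$ moves. Thus the bipartite graph of crossing edges is stable. Apply Lemma 2.5 to it with $D'=D$. Pendant edges are also declared loose, and are owned by their leaves.

A vertex $u$ has at least $q/3$ crossing or pendant edges. So it has $2\theta q$ edges in one piece, or $2\theta q$ loose edges that it does not own. Choose such a piece as the *home* of $u$. In the second case, let the home be the set of loose edges at $u$ that $u$ does not own, and call $u$ *free*. Choose again when $u$ changes side or has fewer than $\theta q$ edges in its home. By stability, we can afford $q\cdot\mathrm{polylog}\,n$ changes for each new choice.

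Identify the colors with the group $\Gamma=V_0\times V_1\times\mathbb Z_{q/g^2}$, where $V_0,V_1$ are binary vector spaces of size $g$. The *bins* of a vertex on side $i$ are the cosets of $V_i$. Bins of opposite sides share at most one color.

Fix $g$ sequences of $J$ elements of $\Gamma$, and two more elements $t',t''$. Let $W$ be the set of elements of the sequences, and call the first sequence $t_1,\dots,t_J$. Write $\mathsf T_t$ for translation by $t$. We require:

- no signed sum of one, two or three distinct chosen elements lies in $V_0+V_1$;
- the operator $\mathsf A=\prod_j(I+\mathsf T_{t_j})/2$ sends each point mass to within $n^{-20}$ of uniform in $\ell_1$, and likewise for the other sequences.

Random elements work. The first condition holds because $q\gg g$. The second follows from Parseval's identity, since $\mathbb E|(1+\chi(t))/2|^2=1/2$ for each nontrivial character $\chi$.

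## 3 The Absorber

We first describe the absorber of a piece $H$ as an abstract pattern, and embed it in Section 3.3. It *reserves* some edges and slots, and every edge has a *nominal* color. In each valid state, including the nominal one, every reserved slot is used exactly once.

### 3.1 Gadgets

**Wires.** The pattern consists of *tokens*, which are vertices or edges with prescribed sides, joined by *wires*. A wire with colors $\{\alpha,\beta\}$ is a path colored alternately, and it reserves both colors at its interior vertices. It has two states. Its end edges have the same color exactly when its ends are on opposite sides.

**Leads.** An *arc* $[\alpha,t]$ goes from color $\alpha$ to color $\alpha+t$. A *flow* is a formal linear combination of arcs, with $[\alpha,0]=0$. Its divergence is outflow minus inflow.

A *lead* on $[\alpha,t]$ is a wire with colors $\{\alpha,\alpha+t\}$ that runs from a *source* vertex to the adder of that arc, defined below. In its nominal state it carries no flow. When switched, it carries one unit on its arc. This unit goes from the old to the new color at the source if the source is on side 0, and the other way on side 1. Accordingly, each lead is *positive* or *negative*.

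**Books.** A *book* for colors $\alpha,\beta$ is an edge with an $\alpha$-end, a $\beta$-end, and several *links*. The links have distinct colors $p\notin\{\alpha,\beta\}$. Link $p$ has an $\{\alpha,p\}$-wire at the $\alpha$-end and a $\{\beta,p\}$-wire at the $\beta$-end.

Exactly one link is *active*. The book's edge has that link's color, and the link's wires start with $\alpha$ and $\beta$. The wires of each other link $p$ start with $p$. So each end uses the same set of colors whichever link is active, and the book reserves these slots. Two books whose $\alpha$-ends are on opposite sides can share a link, which is then active in both or in neither.

**Adders.** The *adder* of an arc from $\alpha$ to $\beta$ is built on a hypercube of the least dimension $m\ge2$ that has a separate node for every lead. Each node has $4m$ *node books*, with $\alpha$-end on side 0. Each hypercube edge has 8 *edge books*, with $\alpha$-end on side 1. An edge book shares a link with every node book at both of its nodes.

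A positive lead is attached to a node book at its node. A negative lead is attached to an edge book in the first coordinate direction at its node. Distinct leads use distinct books.

To attach a lead, give the book one more link $p$. Its two wires end, together with the lead, at a *joint*. This is a vertex on the side of the book's $\alpha$-end, and it reserves $\alpha,\beta,p$. The lead must end in $\alpha$ if the link is active, and in $\beta$ otherwise. By the choice of sides, the link is active exactly when the lead is switched. Link colors are chosen greedily from $O(\ell)$ colors.

**Lemma 3.1.** An adder has a valid state whenever its leads carry net flow zero. This state can be maintained with $\mathrm{polylog}\,n$ recolorings per switched lead.

*Proof.* The switched leads occupy equally many node books and edge books, and we must match the remaining books along links. Regard the remaining edge books as edges of a multigraph on the nodes, with multiplicities at least 6. We need an orientation in which each in-degree is the number of remaining node books. Every excess is at most 1 in absolute value, the excesses sum to zero, and $|\partial S|\ge6\min(|S|,|S^c|)$. Apply Lemma 2.4. ∎

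**Stars.** A *star* with parameters $(\alpha,j)$ has a center on side $1-i$. There it reserves the *palette*
$$\alpha+V_i+\{0,\ t_j,\ t',\ t_j+t'\},$$
which consists of four bins of side $i$. The first two bins are *open*. The *type* of the star is $(\alpha+V_i,j)$.

Split the palette into *cells*, the cosets of a fixed subspace of $V_i$ of size $\kappa$. The cells form a hypercube whose directions are $t_j$, $t'$ and a basis of a complementary subspace. The center has $4g$ edges, of two kinds.

- There are $g'=\lfloor\theta g/(10\kappa\ell^4)\rfloor$ *seats*. Their nominal colors lie in distinct cells outside the open bins. If the far end $u$ of a seat has home $H$, the seat is a *helper* of $u$ and reserves no slot at $u$. Any other seat keeps its nominal color and reserves that slot at its far end.
- The other edges are *ports*, spread evenly over the edges of the hypercube. A port may take any color in its two cells. Let $p$ be one of these colors plus $t''$. The port's far end reserves both cells and $p$. For every color $c$ in the cells, it is the source of a lead on $[c,p-c]$. This lead starts with $p$ if the port has color $c$, and with $c$ otherwise.

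**Lemma 3.2.** If the seats have distinct colors from the palette, at most $\ell^3$ in each cell, then the ports can take exactly the remaining colors.

*Proof.* We must orient the ports towards cells. The excesses sum to zero and are at most $2\ell^3$ in absolute value. Each hypercube edge has at least $\kappa/\ell\ge\ell^4$ ports. Apply Lemma 2.4. ∎

This lemma also supplies the nominal colors of the ports. When a port changes from $c_0$ to $c$, its leads carry a unit of flow along $c\to p\to c_0$, up to a sign that depends only on the side of the star.

**Rotors and sinks.** A *rotor* for a cycle of arcs through distinct colors $c_1,\dots,c_r$ is a vertex on side 0 that reserves these colors and has one lead on each arc. Switching all its leads sends a unit of flow around the cycle, in a direction set by the nominal state.

A *sink* is a vertex with one lead and one pendant edge, and it reserves the lead's two colors. Its lead can be switched freely.

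### 3.2 Cancelling the Errors

The leads of ports use arcs $[\alpha,t]$ with $t$ in a set $Z$ of size $\tilde O(1)$. Define the *faces*
$$\square(\alpha,t,j)=[\alpha,t]+[\alpha+t,t_j]-[\alpha+t_j,t]-[\alpha,t_j]\qquad(t\in Z,\ j\le J),$$
$$\triangle(\alpha,t)=[\alpha,t]+[\alpha+t,t]-[\alpha,2t]\qquad(t\in2^iZ,\ 0\le i<J).$$
Each arc occurs in $\tilde O(1)$ faces. A face is a closed walk, so it splits into at most two cycles.

**Lemma 3.3.** Every flow $F$ on the arcs of ports with $\|F\|_\infty\le n^3$ is a combination of faces plus a remainder, where:

- the coefficients are linear in $F$, with $\ell_\infty$ norm $O(\|F\|_\infty)$ for squares and $\tilde O(\|F\|_\infty)$ for triangles, and $\ell_1$ norm $\tilde O(\|F\|_1)$;
- the remainder is $\tilde O(\|\mathrm{div}F\|_\infty+1)$ on each arc.

*Proof.* We have
$$F-\mathsf T_{t_j}F=\sum_{\alpha,t}F(\alpha,t)\,\square(\alpha,t,j)+\sum_\alpha\mathrm{div}F(\alpha)\,[\alpha,t_j].$$
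Use this to replace $F$ by $(F+\mathsf T_{t_j}F)/2$ for $j=1,\dots,J$ in turn. Averaging does not increase the norms of the flow or of its divergence. Up to an error $o(1)$ per arc, we are left with $\sum_tc_t\sum_\alpha[\alpha,t]$, where $c_t$ is the mean of $F(\cdot,t)$. Now apply
$$\sum_\alpha[\alpha,t]=\tfrac12\sum_\alpha\triangle(\alpha,t)+\tfrac12\sum_\alpha[\alpha,2t]$$
$J$ times. What remains is $o(1)$ per arc. ∎

A piece $H$ gets an absorber if one of its sides has at least $\theta q$ vertices. Fix such a *large side*. Since the graph is simple, every home piece qualifies, and $|E(H)|\ge\theta qD$. Let $N$ be $|E(H)|$ rounded up to a power of two. The absorber contains:

- $\lceil\sigma N/(\theta g'Jq)\rceil$ stars for each side and each $(\alpha,j)$;
- $\tilde O(\sigma N/q)$ rotors in each direction for each cycle of each face;
- $\Lambda_3^3$ sinks of each sign, on the large side, for each arc that occurs in a face;
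- an adder for each such arc.

Each arc has $\tilde O(\sigma N/q)$ port leads, and we take enough rotors for the coefficients in Lemma 3.3. We make all choices invariantly under translation by $\Gamma$. Each color is involved in $\tilde O(\sigma N/q)$ tokens and wires. We rebuild the pattern when $N$ changes or the large side becomes too small. As pieces only shrink, the pattern is stable.

**Lemma 3.4.** Suppose the helpers of $H$ have a stable coloring such that:

1. at each star they have distinct colors from the open bins, at most $\ell^3$ in each cell;
2. for each side and color, the number of helpers with that color at stars on that side is within $\Lambda_3^2$ of its nominal value.

Then the absorber has a stable valid state extending this coloring.

*Proof.* Color the ports by Lemma 3.2, redoing a star whenever its seats change. Their leads carry a stable flow $F$. At each star the ports use the colors not used by the seats, so condition 2 gives $\|\mathrm{div}F\|_\infty\le2\Lambda_3^2$.

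Round the coefficients of Lemma 3.3 stably, and switch rotors to cancel that combination of faces. An integer flow of $\tilde O(\Lambda_3^2)$ per arc remains, and the sinks cancel it. Every adder now sees net flow zero, so Lemma 3.1 applies. ∎

**Free vertices.** A free vertex $u$ has $\lceil\sigma q/J\rceil$ *small stars* for each $j$. A small star has one seat, which is an edge $uv$ in the home of $u$ and is a helper of $u$. It reserves a palette at $v$ as above. If $v$ is not a leaf, then $4g-1$ pendant edges at $v$, called *fillers*, take the colors not used by the helper. No condition on sums is needed here.

### 3.3 Planting

Stars, seats, ports, fillers, rotors, sinks, books, joints and wires are *objects*. The *ideal experiment* places them as follows, ignoring collisions.

- A book is a uniform edge of $H$. A rotor, joint or star center is the end of a uniform edge of $H$ on the prescribed side.
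- A seat or port is a uniform edge of $H$ at its center.
- A sink is a uniform vertex of the large side, with a uniform pendant edge.
- A small star takes a uniform home edge and a uniform $\alpha$. Its fillers are uniform pendant edges.
- A wire is a random walk in $H$ of length $L$ or $L+1$ between its ends. We condition on its interior vertices being distinct and avoiding its two tokens. If these tokens share a vertex, the wire is *empty*.

If the tokens of a wire share a vertex, then some slot there is reserved twice. So a placement without collisions has no empty wire.

Let $\pi(x)$ be the expected number of objects reserving resource $x$, and let $\pi(A)=\sum_{x\in A}\pi(x)$. By symmetry, $\pi(v,\alpha)=\pi_v$ does not depend on $\alpha$. Let $\sigma_uq$ be the expected number of helpers of $u$. Each seat is a uniform edge of its piece, so $\sigma\le\sigma_u\le4\sigma/\theta$. For leaves put $\pi_v=0$ and $\sigma_v=1$.

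A *test family* is a family of sets of at most five resources, with each resource in polylogarithmically many members. The largest such number is its *degree*. We prove the next lemma in Appendix A.

**Lemma 3.5.** The vector $\pi$ is stable, $\pi(x)=\tilde O(\sigma)$, and every original vertex $u$ satisfies
$$\sum_{e\ni u}\pi(e)=q(\pi_u+\sigma_u\pm\sigma^2).\tag{1}$$
Given test families and edge sets with ranks, there is a stable placement of all objects without collisions such that:

1. Each bin of each vertex $u$ has $\tilde O(\sigma)g$ reserved slots, and $u$ has $(1\pm1/Q)\sigma_ug/J$ helpers of each type.
2. In a test family $\mathcal T$ of degree $c$, at most $\tilde O(\sigma)|\mathcal T|+c^2\Lambda_1b$ members contain a reserved resource. If each member lies inside a triple, this number is $\sum_{A\in\mathcal T}\pi(A)\pm(\gamma|\mathcal T|+c^2\Lambda_1b)$.
3. An edge set $Y$ has $\pi(Y)/q\pm(\gamma|Y|/q+\Lambda_1b)$ reserved edges of each nominal color.

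## 4 Low-Recourse Dynamic Algorithm

We use the following form of the nibble, proved in Appendix B.

**Lemma 4.1.** Consider a stable hypergraph with hyperedges of size at most 3 and degrees at most $2d$, in which two nodes share at most one hyperedge. Let it have stable weights $0\le z_h\le2/d$ with $z(x):=\sum_{h\ni x}z_h\le1-\tau/2$. Given tests with ranks, there is a stable matching and a stable division of the unmatched nodes into *intact* and *wasted* nodes, such that:

1. A test family $\mathcal T$ of degree $c$ has $\sum_{A\in\mathcal T}\prod_{x\in A}(1-z(x))\pm(\epsilon|\mathcal T|+c^2\Lambda_0b)$ fully intact members.
2. A node set $X$ has at most $\epsilon|X|+\Lambda_0b$ wasted nodes.
3. A hyperedge set $\mathcal S$ has $\sum_{h\in\mathcal S}z_h\pm(\epsilon|\mathcal S|/d+d^2\Lambda_0b)$ members in the matching.

**The contracted graph.** For each piece and side, the vertices on that side with that home form a *group*. All other vertices, including leaves, form one more group. Give each edge a fixed direction. The bipartite multigraph $G^\circ$ has a left and a right node for each group, and an edge from $u$ to $v$ joins the left node of $u$'s group to the right node of $v$'s group. This multigraph is stable. Decompose it by Lemma 2.5 with $D'=1$.

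A nonempty node set $S$ in a piece $H^\circ$ divides the edges of $H^\circ$ into four sets, according to which of their ends lie in $S$. We call these *cut tests* and give them rank $|S|$. Below, $Y$ ranges over cut tests, and families derived from $Y$ inherit its rank. Every test we use is determined before the step that enforces it.

**Step I: Sampling and planting.** Sample each triple with probability $d/q$. By Fact 2.2, enforce that each resource lies in $(1\pm\gamma)d$ sampled triples, and that all sums over sampled triples used below are concentrated with relative error $\gamma$. Then place the absorbers and small stars by Lemma 3.5.

**Step II: The nibble.** Take the hypergraph of sampled triples with no reserved resource. Give a triple of the edge $uv$ the weight
$$z=(1-\tau)(1+\pi_u+\pi_v)/d.$$
Apply Lemma 3.5(2) to the sampled triples at a resource, with that resource removed. For an unreserved edge this gives $z(e)=1-\tau\pm O(\gamma)$. For an unreserved slot it gives, using (1),
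$$z(u,\alpha)=\frac{1-\tau}q\sum_{e=uv}(1+\pi_u+\pi_v)(1-\pi(e)-\pi_v)\pm O(\gamma)=(1-\tau)(1-\sigma_u)\pm O(\gamma).$$
From now on, $\delta$ denotes a quantity that is $\tilde O(Q^{-2})$. We have shown that
$$1-z(e)=(1\pm\delta)\tau,\qquad 1-z(u,\alpha)=(1\pm\delta)\sigma_u.\tag{2}$$
Apply Lemma 4.1, and color each matched edge with the color of its triple.

Consider the sampled triples of color $\alpha$ on edges of $Y$. By Lemmas 3.5(2) and 4.1(3), the number of them matched is
$$(1-\tau)\frac{|Y|-\pi(Y)}q\pm\left(O(\gamma)\frac{|Y|}q+\Lambda_2b\right).\tag{3}$$

**Step III: Two colors for each leftover edge.** Call an edge *leftover* if it is neither reserved nor matched. Its *list* consists of the arcs $[\alpha,t]$ with $t\in W$ such that its triple of color $\alpha$ was sampled, and the slots of $\alpha$ and $\alpha+t$ are intact at both ends.

**Lemma 4.2.** The leftover edges have a stable choice of arcs from their lists, with disjoint slots, such that each arc is chosen by
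$$(1\pm\delta)\rho|Y|\pm\Lambda_2b$$
edges of each cut test $Y$, where $\rho=\tau/(q|W|)$.

*Proof.* By Lemmas 3.5(2) and 4.1(1) and by (2), the list of $uv$ has size $(1\pm\delta)d|W|\sigma_u^2\sigma_v^2$. Give each leftover edge the uniform distribution on its list.

Fix an intact slot $(u,\alpha)$. By Lemma 4.1(1), $O(\sigma_u|W|)$ arcs at $\alpha$ have their other color intact at $u$. For each of these arcs, count the leftover edges $uv$ that list it, with weight $\sigma_v^{-2}$. By Lemma 4.1(1, 2), intact edges contribute $O(\tau d)$ and wasted edges contribute $O(\epsilon d/\sigma^2)$. So the expected number of edges using the slot is $O(\tau/\sigma_u)=O(Q^{-2})$, and Lemma 2.3 applies.

Now fix $Y$ and an arc $[\alpha,t]$. Take the edges of $Y$ whose triple of color $\alpha$ was sampled, of which there are $d|Y|/q$ in expectation. Form a test family from each such edge $uv$ and its four slots, with weight $\sigma_u^{-2}\sigma_v^{-2}$.

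Up to the additive errors of the lemmas, planting removes an $\tilde O(\sigma)$ fraction of the members. Each remaining member contributes $(1\pm\delta)\tau$ in Lemma 4.1(1), and wasted edges add $O(\epsilon\sigma^{-4})$ per member. Dividing by $d|W|$, the total probability of the arc on $Y$ is $(1\pm\delta)\rho|Y|\pm d^{O(1)}b$. Lemma 2.3(2) finishes the proof. ∎

**Step IV: Balancing.** Let $x(e,\alpha)=1$ if $e$ has color $\alpha$, either nominally or from Step II. Let $x(e,\alpha)=1/2$ if $\alpha$ is an end of the arc chosen by $e$, and 0 otherwise. Adding Lemma 3.5(3), equation (3) and Lemma 4.2 gives
$$\sum_{e\in Y}x(e,\alpha)=\frac{|Y|}q\pm\left(\delta\tau\frac{|Y|}q+\Lambda_2^2b\right).\tag{4}$$

**Lemma 4.3.** The leftover edges have a stable choice of one of their two colors with the following property. Count reserved edges with their nominal colors. Then for every group $U$ of a piece, each color appears $|U|\pm\Lambda_3^2$ times at the vertices of $U$.

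*Proof.* Work in one piece $H^\circ$. For a node $v$, let $I_v(\alpha)=\sum_{e\ni v}(x(e,\alpha)-1/q)$. This vector sums to zero.

We first route it along arcs. For any vector $I$, the vector $(I-\mathsf T_tI)/2$ is the divergence of $\frac12\sum_\alpha I(\alpha)[\alpha,t]$. Telescope along each of the $g$ sequences and average. This gives a linear map $\mathsf R$ such that, for the zero-sum vectors considered here,
$$\mathrm{div}\,\mathsf RI=I\pm1,\qquad\|\mathsf RI\|_\infty\le\|I\|_\infty/g,\qquad\|\mathsf RI\|_1\le J\|I\|_1.$$

Fix an arc $a$ from $\alpha$ to $\beta$. Let $d_a(v)$ be the number of edges at $v$ that chose $a$. We will color
$$d_a(v)/2+(\mathsf RI_v)(a)\pm\Lambda_3\tag{5}$$
of them with $\beta$. If $d_a(v)=0$, then Lemma 4.2 gives $\rho\deg(v)=O(\Lambda_2)$, and (4) shows that (5) already holds.

Take the edges that chose $a$ and their endpoints. Add a *ground* node, joined to each of these nodes by $\Lambda_3$ parallel edges. An edge oriented towards its left node gets color $\beta$, and otherwise $\alpha$. Put $s(v)=1$ for left nodes and $s(v)=-1$ for right nodes. Choose stable integer targets with excess $s(v)(\mathsf RI_v)(a)\pm1$. Give the ground the target that makes the total excess zero.

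To check Lemma 2.4, it suffices to consider sets $S$ that avoid the ground. Write $\partial S$ for the cut in $H^\circ$. By Lemma 4.2, the cut of $S$ in the new graph has size
$$c(S)\ge\tfrac12\rho|\partial S|+\tfrac12\Lambda_3|S|.$$
Edges inside $S$ cancel in $\sum_{v\in S}s(v)I_v$. So by (4), the excess of $S$ is at most $J\delta\rho|\partial S|+O(\Lambda_2^2|S|)\le c(S)/4$ in absolute value.

It remains to bound the conductance. If $S$ has at most half the volume of $H^\circ$, then Lemma 4.2 bounds its new volume by $O(c(S)/\phi)$. Otherwise, the same lemma shows that the chosen edges have $O(c(S)/\phi)$ ends outside $S$. Every node other than the ground has such an edge, so the complement of $S$ has new volume $O(\Lambda_3c(S)/\phi)$.

Lemma 2.4 therefore gives a stable orientation satisfying (5). Summing (5) over the arcs at a color, each node $v$ sees that color $\deg(v)/q\pm O(|W|\Lambda_3)$ times. Finally, sum over the $O(\ell)$ pieces containing the two nodes of $U$. Their degrees total $q|U|$. ∎

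**Step V: Coloring the helpers.** Let $R_u$ be the set of colors whose slot at $u$ is neither reserved nor used in Steps II–IV. The vertex $u$ has degree $q$, and its edges other than its own helpers use each remaining color once. So $|R_u|$ equals the number of its helpers.

**Lemma 4.4.** The helpers have a stable coloring in which those of each vertex $u$ use exactly $R_u$, and condition 1 of Lemma 3.4 holds at every star.

*Proof.* By Lemmas 3.5(1) and 4.1, each bin $B$ of $u$ has $(1\pm\delta)\sigma_ug$ intact slots and at most $2\epsilon g$ wasted ones. By Lemma 2.3(2), Step III takes at most $\delta\sigma_ug$ of them. So $|R_u\cap B|=(1\pm1/Q)\sigma_ug$.

View each helper of $u$ as an edge between the two open bins of its star. We orient these edges so that bin $B$ has in-degree $|R_u\cap B|$. By Lemma 3.5(1), each excess is at most $2\sigma_ug/Q$ in absolute value. For a set $S$ of at most half the bins,
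$$|S|/2\le\|1_S-\mathsf A1_S\|_1\le\tfrac12\sum_j\|1_S-\mathsf T_{t_j}1_S\|_1.$$
So at least $|S|$ types cross the cut, and $|\partial S|\ge\sigma_ug|S|/(2J)$. Lemma 2.4 gives a stable orientation.

Next we prevent conflicts at the centers. Fix a star and an open color $\alpha$. By Lemma 4.1(1, 2), at most $10\sigma g'/\theta$ of its helpers belong to vertices $u$ with $\alpha\in R_u$. *Offer* $\alpha$ to at most one of these helpers, choosing each with probability $p_0=\theta/(10\kappa\sigma g')$. The total probability is at most $1/\kappa$. So we can enforce that each cell has at most $\ell^3$ offered colors.

Fix $u$ and $B$, and let $m=|R_u\cap B|$. The helpers of $u$ lie in distinct stars. Hence the offers of colors in $R_u\cap B$ to helpers oriented towards $B$ form an $m\times m$ random bipartite graph with independent edges, and $mp_0\ge\ell^4/2$. By Hall's theorem, it lacks a perfect matching with probability at most
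$$2\sum_{s\ge1}m^{2s}e^{-sp_0m/2}\le e^{-\ell^3}.$$
This event depends on polylogarithmically many variables, so it is negligible. We enforce that a perfect matching exists, and recompute it whenever this small graph changes. ∎

**Proof of Theorem 1.1.** Consider a group $U$ of a piece and a color $\alpha$. At each $u\in U$, the color $\alpha$ appears exactly once if we count the helpers of $u$ with their colors from Step V, and all other reserved edges nominally. By Lemma 4.3, it appears $|U|\pm\Lambda_3^2$ times in total if the helpers are also counted nominally. Subtracting gives condition 2 of Lemma 3.4.

That lemma completes the coloring of the absorbers, and the fillers complete the small stars. Every slot is now used exactly once. So we have a proper $q$-edge-coloring with total recourse at most $RT+\mathrm{poly}(n)$, for a polylogarithmic integer $R$.

It remains to remove the additive term. For a properly colored graph $X$, let $\Phi(X)$ be the least integer such that some deterministic algorithm started at $X$ has recourse at most $RT+\Phi(X)$ for all $T\ge0$ and all sequences. We have shown that $\Phi(\emptyset)$ is finite.

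If $\Phi(X)$ is finite, every update has a reply $X'$ whose cost is at most $R+\Phi(X)-\Phi(X')$. Always make such a reply. Deleting all edges shows that $\Phi(\emptyset)\le\Phi(X)+R|E(X)|$. So $T$ updates from the empty graph cost at most $RT+\Phi(\emptyset)-\Phi(X)\le2RT$. For given $n$ and $\Delta$, the replies and the potential form a finite table, and a table satisfying these inequalities can be found by exhaustive search. ∎

## 5 Conclusions and Open Questions

Polylogarithmic recourse suffices to keep an edge coloring within an additive polylogarithm of optimal, for every degree and without randomness. We close with two questions.

**Vizing's Bound.** Is polylogarithmic recourse possible with $\Delta+1$ colors? Our extra colors supply the pendant edges of sinks and fillers. Without them, Step IV would need constant discrepancy.

**Update Time.** Can the algorithm be made fast, or its bound worst-case? We search over exponentially many cut tests and rebuild whole pieces, so both would need further ideas.

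# Appendix

## A Analysis of Planting (Proof of Lemma 3.5)

Order the objects in seven *kinds*:

1. stars, including small stars with their seats;
2. other seats, ports and fillers;
3. rotors and sinks;
4. node books;
5. edge books;
6. joints;
7. wires.

The *ancestors* of an object are those on which its placement depends, directly or indirectly. It has at most three, all of distinct earlier kinds. It has $\tilde O(g)$ descendants.

### A.1 The ideal experiment

**Claim A.1.** Given its ancestors, an object reserves any fixed resource with probability $\tilde O(1/D)\le\zeta$. Moreover $\pi(x)=\tilde O(\sigma)$, equation (1) holds, and the expected number of objects that reserve two given resources of a triple is at most $\sigma^2$.

*Proof.* Let $P$ be the random walk on a piece $H$. Since $H$ is simple, $P^s(x,y)\le1/D$ for $s\ge1$. By Cheeger's inequality [22], its second eigenvalue is at most $1-\phi^2/2$. Hence, for $s\ge L/3$ of the right parity,
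$$P^s(x,y)=(1\pm n^{-20})\deg_H(y)/|E(H)|.\tag{6}$$

Call a walk conditioned only on its ends a *bridge*. Any two positions cut a bridge into three parts, one of which has length at least $L/3$. Apply (6) to that part and use reversibility. It follows that an interior position equals a given vertex, or another given position, with probability $O(1/D)$. So the further conditioning of a wire is on an event of probability at least $1/2$. This proves the first assertion for wires. For other objects it is immediate from the minimum degree and $\theta q,C\gg D$.

Apart from sinks, the vertices of tokens in $H$ are stationary on their sides, and the two ends of a wire are independent. So the law of a nonempty wire is at most three times that of a stationary walk. Sinks involving a given color occur at a vertex $v$ at most $\tilde O(\Lambda_3^3/q)\le\sigma\deg_H(v)/q$ times in expectation. They are therefore dominated by $\sigma N/q$ stationary tokens.

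Each color is involved in $\tilde O(\sigma N/q)$ objects of $H$. So $H$ puts load $\tilde O(\sigma)\deg_H(v)/q$ on a slot at $v$, and $\tilde O(\sigma)$ on an edge. Small stars put load $O(\sigma/\theta)$ on home edges. A vertex owns $O(\ell D)$ loose edges, so their slots and fillers add load $\tilde O(gD/C)$. The pendant edges of sinks add $\tilde O(\Lambda_3^3/C)$.

A stationary walk that visits one of two vertices goes on to visit the other with probability $\tilde O(1/D)$. Also, objects involving a given color reserve a given edge $\tilde O(\sigma g/q)$ times in expectation. This proves the bound on pairs.

Finally, reserved edge ends at $u$ correspond to reserved slots at $u$, apart from the helpers of $u$ and the missing ends of empty wires. Given one of its tokens, a wire is empty with probability $O(1/D)$. This gives (1). ∎

### A.2 Thinning

We next reduce every distribution to a short list. Going through the kinds in order, sample $K$ independent *candidates* for each object and each choice of candidates for its ancestors. In the *thin experiment*, every object picks uniformly from the appropriate list. We enforce that a resource occurs in at most a $2\zeta$ fraction of any list.

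A *statistic* is a sum $\sum_of_o$, where $0\le f_o\le\tilde O(1)$ depends on the placements of $o$ and its ancestors. Consider its expectation when the first $i$ kinds are thin and the others are ideal. Given the earlier candidates, this is a constant plus a sum of independent terms, one for each candidate of kind $i$. Here we use that ancestors have distinct kinds. Each term is $\tilde O(g/K)$, and the mean of the sum is the corresponding expectation for $i-1$. By Fact 2.2(1), we can enforce
$$\mathbb E_{\rm thin}=(1\pm O(\zeta))\,\mathbb E_{\rm ideal}\pm O(\zeta b),\tag{7}$$
and the same for the intermediate experiments. We do so for the loads and pair loads of Claim A.1, the numbers of helpers of each type, the counts in part 3 of the lemma, and the expected number of bridges through each edge.

The candidates' distributions are stable. Suppose $H$ loses a fraction $\nu$ of its edges. A uniform edge changes in distribution by $\nu$. A seat or port changes by its probability of using a lost edge.

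By (6), a bridge with vertices $v_i$ has probability $(1\pm2n^{-20})|E(H)|/\prod_i\deg_H(v_i)$. Degrees only fall. So the law of a bridge changes by at most its probability of using a lost edge, plus $\nu+O(n^{-20})$. The conditioning of a wire multiplies this by a constant.

By (7), these changes sum to $\mathrm{polylog}\,n$ per lost edge. The same calculation applies to uniform pendant edges, home edges and vertices of the large side. A changed candidate affects polylogarithmically many later lists, and a new home for $u$ affects $q\cdot\mathrm{polylog}\,n$ candidates. So Lemma 2.1 makes the candidates stable. Applied to the ideal experiment, the same bounds show that $\pi$ is stable.

### A.3 Choosing the placements

Each object draws $k$ uniform indices in $[K]$. Process the kinds in order. Given the final placements of its ancestors, an object's indices name $k$ options. Choose among them as in Lemma 2.3, forbidding resources reserved by earlier kinds. An object with no usable option takes its first one. In conflicts between stars, we treat each bin of a palette as one resource.

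Whether a resource is reserved depends on $K^{O(1)}$ indices and candidates. Each index or candidate affects $K^{O(1)}$ resources. So all events below have suitable scopes, and Lemma 2.1 yields a stable placement once we show that they are unlikely.

A *variant* of an object is the placement obtained by selecting one index for it and one for each ancestor. There are at most $k^4$ variants, each distributed as in the thin experiment. The *primary* variant uses all first indices. Every option is a variant.

**No collisions, and part 1.** Each estimate in this part fails with probability $e^{-\Omega(\ell^3)}$.

Fix a resource. Its expected use by one kind, given the earlier kinds, is at most the corresponding sum over all variants of the ancestors. This sum has mean $\tilde O(\sigma)$. Each object contributes $\tilde O(\zeta)$ and shares ancestors with $\tilde O(g)$ other objects. Split the objects into $\tilde O(g)$ classes with disjoint ancestors, and apply Chernoff's bound to each class. The conditional load is then $\tilde O(\sigma+g\zeta)=\tilde O(\sigma)$.

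Given the earlier kinds, the options are independent. So for weights $\omega$ on resources under which each placement weighs at most $M$, the total weight reserved is
$$\tilde O(\sigma\|\omega\|_1+M).$$
Take $\omega(x)$ to be the fraction of a list that uses $x$, for an object other than a star. Then $\|\omega\|_1=\tilde O(1)$ and $M=\tilde O(g\zeta)$, so only an $\tilde O(\sigma)$ fraction of the list is forbidden. Thus Lemma 2.3 applies to every kind with $\lambda=\tilde O(\sigma)$, and there are no collisions.

Next take $\omega$ to be the indicator of a bin of $u$. A palette at $u$ meets this bin in at most four slots, so $M=\tilde O(1)$. This gives the first half of part 1.

The helpers of a free vertex are counted by Lemma 2.3(2) and (7). For any other $u$, fix a type. Weight each star candidate of that type by the expected number of its seats whose first option is a helper of $u$. These weights are at most 1. Apply Lemma 2.3(2) first to the stars and then to the seats, noting that helper placements are never forbidden. We get $(1\pm\tilde O(\sigma))\sigma_ug/J\pm\tilde O(1/\sigma)$ helpers, as required.

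**Parts 2 and 3.** We use the following bound.

$(\ast)$ *Condition on the indices of an object and its ancestors. The expected number of variants of other objects that use a given resource is $\tilde O(\sigma)$.*

Indeed, objects with no conditioned ancestor contribute at most $k^4$ times the thin load. Each of the $\tilde O(g)$ others contributes at most $2k^4\zeta$.

We claim that replacing primary placements by final ones changes a nonnegative count by an $\tilde O(\sigma)$ fraction of its thin mean, in expected absolute value. Consider a nonempty variant that is primary but not final, or final but not primary. Among its object and the ancestors, let $o'$ be the first that does not keep its primary placement. There are two cases.

- The primary placement of $o'$ meets a variant of an object outside this family. By $(\ast)$, this has probability $\tilde O(\sigma)$ given our variant.
- It meets the primary placement of an earlier member of the family. Then $o'$ is a token of a wire, and the primary wire is empty. So our variant is final, and it uses an index of $o'$ other than the first. The first index is independent of our variant, and it causes such a collision with probability $\tilde O(g\zeta)$.

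Summing over variants proves the claim.

Let $A$ lie inside a triple. By inclusion–exclusion, $(\ast)$ and the bound on pair loads, primary placements meet $A$ with probability $\pi(A)\pm\tilde O(\sigma^2)$. By the claim, so do final placements. For a general $A$, the probability is $\tilde O(\sigma)$. Fact 2.2(2) now gives part 2.

By symmetry, the count in part 3 has ideal mean $\pi(Y)/q=\tilde O(\sigma)|Y|/q$. So (7), the claim, and Fact 2.2(2) with $N=|Y|/q+b$ give part 3. ∎

## B Analysis of the Nibble (Proof of Lemma 4.1)

Put $s_i(x)=1-i\eta z(x)$ and $s_i(A)=\prod_{x\in A}s_i(x)$. For $i\le1/\eta$ we have
$$s_i(x)\ge m_i:=\max(1-i\eta,\tau/2),\qquad\sum_i\eta/m_i=O(\log(1/\tau)).$$
Initially all nodes are intact. In round $i=0,\dots,1/\eta-1$, mark each fully intact hyperedge $h$ with probability $\eta z_h/s_i(h)$. Nodes of marked hyperedges cease to be intact. A marked hyperedge joins the matching if it meets no other marked hyperedge, and otherwise its nodes are wasted. We maintain each round by a separate use of Lemma 2.1.

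**Part 1.** For a family $\mathcal T$, let $X_i(\mathcal T)$ be the sum of $1/s_i(A)$ over the members that are intact before round $i$. For each node $x$, we also track the family $\{h\setminus x:h\ni x\}$ with weights $z_h$. It has degree 1. Let $e_i$ be the largest deviation of its sum from $z(x)$, over all $x$.

The marking probabilities at an intact node $x$ sum to $\eta(z(x)\pm e_i)/s_i(x)$. While $e_i\le1$, this is at most $2\eta/m_i$. Two nodes share at most one hyperedge, whose marking probability is at most $\eta^2$. So
$$\mathbb EX_{i+1}(\mathcal T)=X_i(\mathcal T)\left(1\pm O(\eta e_i/m_i+\eta^2/\tau^2)\right).$$
Apply Fact 2.2(2) to the number of members lost in the round. We enforce that $X_{i+1}$ is within $\eta^2|\mathcal T|+c^2\eta^{-3}b$ of its mean. For the families of nodes, this gives
$$e_{i+1}\le(1+O(\eta/m_i))e_i+O(\eta^2/\tau^2).$$
Hence $e_i\le\eta\tau^{-O(1)}$ throughout. Summing over the rounds, every family satisfies
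$$X_i(\mathcal T)=|\mathcal T|\pm\left(\eta\tau^{-O(1)}|\mathcal T|+O(c^2\eta^{-4}b)\right).$$
Weighting each member by $s_{1/\eta}(A)$ gives part 1.

**Parts 2 and 3.** A node is wasted in a given round with probability $O(\eta^2/\tau^2)$. The expected number of members of $\mathcal S$ matched in round $i$ is
$$(1-O(\eta/\tau))\,\eta\sum_{h\in\mathcal S\text{ intact}}z_h/s_i(h),$$
and the sum is tracked as above, with degree at most $2d$. One mark changes the status of at most three other marked hyperedges, so it changes either count by $O(1)$.

A wasted node is certified by two marks. The number matched is the number marked minus the number marked with a conflict, and these are certified by one and two marks each. Apply Fact 2.2(2) with $\delta=\eta^2$, and $N=|X|$ or $N=|\mathcal S|/d$. Summing over the rounds gives parts 2 and 3.

**Stability.** Let $N_i$ be the total change of the set of nodes intact before round $i$. Each such change moves the marking distributions by at most $2\eta/m_i$. Changes of the hypergraph and its weights move them by a stable amount. So Lemma 2.1 gives
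$$N_{i+1}\le(1+24\eta/m_i)N_i+T\cdot\mathrm{polylog}\,n+\mathrm{poly}(n).$$
The product of these factors is $\tau^{-O(1)}$, which is polylogarithmic. ∎

## C Deferred Proofs from Section 2

**Proof of Lemma 2.1.** We use two randomized operations. In both, each variable draws a fresh value $\xi'$ from its current distribution. It adopts this value if it is *dropped* or *pulled*.

- When $\mu$ changes to $\mu'$, the variable is dropped with probability $(1-\mu'(\xi)/\mu(\xi))^+$ and pulled with probability $(1-\mu(\xi')/\mu'(\xi'))^+$.
- While some event $B$ holds, we *repair* one. Variable $i$ is dropped if $\xi_i\in A_i$ and pulled if $\xi'_i\in A_i$.

Suppose the old value has the old distribution. A direct calculation shows that, in both operations, the new value has the current distribution conditional on being dropped, and also conditional on not being dropped. In a repair, the dropped value itself gives no further information.

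Fix $T$ updates and a *transcript*, which lists the repairs made at each time. Perform these repairs whether or not their events hold. By the previous paragraph, the drops in different operations are independent. The dropped values determine whether the repaired event held. So all listed events hold with probability $\prod_B\Pr[B]$.

The number of drops and the number of pulls are each a sum of independent indicators, with mean at most $V+\sum_Bw(B)$. Put $\lambda=1/(12P)$. By Hölder's inequality with three factors, this transcript contributes at most
$$e^{4\lambda V}\prod_B\Pr[B]^{1/3}e^{4\lambda w(B)}$$
to $\mathbb Ee^{\lambda\cdot\mathrm{cost}}$. At each time,
$$\sum_B\Pr[B]^{1/3}e^{4\lambda w(B)}\le\sum_bn^{O(b)}e^{-b\ell^2/3}\le1/2.$$
So the repairs end almost surely, and summing over transcripts gives $\mathbb Ee^{\lambda\cdot\mathrm{cost}}\le2^{T+1}e^{4\lambda V}$.

By Markov's inequality, the cost exceeds $4V+O((T+1)\ell P)$ with probability at most $n^{-3(T+1)}$. There are at most $n^{2T}$ update sequences of length $T$. Hence some fixed choice of random bits works for all $T$ and all sequences. ∎

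**Proof of Fact 2.2.** For indicator functions $f_i$, part 1 is Chernoff's bound, and the scope has weight $\mathbb EX$. For general $f_i$, round to multiples of $M/\mathrm{poly}(n)$ and sum over level sets.

Part 2 follows from Talagrand's inequality [23] for certifiable functions. Under our hypotheses, it gives
$$\Pr[|X-\mathbb EX|\ge t]\le O(1)\exp\left(-\Omega\left(\frac{t^2}{c^2r(N+t)}\right)\right).$$
For the stated $t$, the exponent is $\Omega(\ell^3b+\delta^2N/(c^2r))$. ∎

**Proof of Lemma 2.3.** Fix an object. The probability mass of its placements blocked by other objects' options is at most a sum of independent terms. Each term is at most $r\lambda$, and the mean of the sum is at most $kr\lambda$. By Chernoff's bound, the sum exceeds $1/4$ with probability $e^{-\Omega(k)}$. Otherwise all $k$ options fail with probability at most $2^{-k}$.

For part 2, Chernoff's bound controls the number of first options in $\mathcal F$. The number taken differs from this by at most the number of objects that have an option in $\mathcal F$ and an unusable first option. That number has mean $O(k^2r\lambda m)$. One option changes it by $O(r)$, and three options certify each object counted. Apply Talagrand's inequality as in Fact 2.2(2), with $\delta=\lambda$ and $N=m$.

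With short uniform lists, each resource occurs in polylogarithmically many lists. So the scopes have weight $(m+1)\,\mathrm{polylog}\,n$. ∎

**Proof of Lemma 2.4.** Call a vertex *low* or *high* if its in-degree is below or above its target. Let $S$ contain all low vertices and no high vertex. Its entering edges outnumber its leaving edges by at most $|\partial S|/2$, so at least $|\partial S|/4$ edges leave it.

Therefore the directed ball around the low vertices grows in volume by a factor $1+1/(4P)$ per step, until it meets a high vertex or exceeds half the volume. The same holds for the reverse ball around the high vertices. So there is a directed path of length $O(P\ell)$ from a low vertex to a high one. Reverse it and repeat. ∎

**Proof of Lemma 2.5.** Keep $O(\ell)$ levels, with at most $2^i$ edges on level $i$. To insert an edge, find the least $i$ such that this edge and all levels up to $i$ fit on level $i$. Merge them there as one new piece. At least half of these edges move up, so merges handle $O(\ell)$ edges per insertion on average.

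After each change, apply the following rules while possible.

- If a vertex has degree less than $D'$ in a piece, remove it. Its edges become loose, are owned by it, and stay on their level.
- If a set $S$ with at most half the volume of a piece has $|\partial S|<\phi\,\mathrm{vol}(S)$, make $S$ a new piece. Evict the cut edges and insert them again.

Between merges, an edge end is on the smaller side $O(\ell)$ times. So evictions are an $O(\phi\ell^2)\le1/2$ fraction of all insertions, and the total change is $O(\ell^2)$ per update. On each level, a vertex lies in at most one piece and owns fewer than $D'$ edges. ∎

## References

1. A. Bar-Noy, R. Motwani, J. Naor. The greedy algorithm is optimal for on-line edge coloring. *IPL*, 1992.
2. A. Bernshteyn. A fast distributed algorithm for (Δ+1)-edge-coloring. arXiv:2006.15703.
3. A. Bernshteyn, A. Dhawan. A linear-time algorithm for (1+ε)Δ-edge-coloring. arXiv:2407.04887.
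4. A. Bernstein et al. Fully-dynamic graph sparsifiers against an adaptive adversary. *ICALP*, 2022.
5. S. Bhattacharya, M. Costa, N. Panski, S. Solomon. Nibbling at long cycles. *SODA*, 2024.
6. S. Bhattacharya, F. Grandoni, D. Wajc. Online edge coloring algorithms via the nibble method. *SODA*, 2021.
7. J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring is (nearly) as easy as offline. *STOC*, 2024.
8. J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring: sharp thresholds. *FOCS*, 2025.
9. Y.-J. Chang, Q. He, W. Li, S. Pettie, J. Uitto. The complexity of distributed edge coloring with small palettes. *SODA*, 2018.
10. A. B. G. Christiansen. The power of multi-step Vizing chains. *STOC*, 2023.
11. I. R. Cohen, B. Peng, D. Wajc. Tight bounds for online edge coloring. *FOCS*, 2019.
12. M. Delcourt, L. Postle. Refined absorption: a new proof of the existence conjecture. arXiv:2402.17855.
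13. R. Duan, H. He, T. Zhang. Dynamic edge coloring with improved approximation. *SODA*, 2019.
14. S. Ehard, S. Glock, F. Joos. Pseudorandom hypergraph matchings. *Combin. Probab. Comput.*, 2020.
15. M. Ghaffari, S. Peng. Constant-time dynamic edge coloring via dynamic splitting and LLL. arXiv:2611.06611.
16. A. Gupta, V. Gurunathan, R. Krishnaswamy, A. Kumar, S. Singla. Online discrepancy with recourse for vectors and graphs. *SODA*, 2022.
17. B. Haeupler, S. Mitrović, S. Ramachandran, W.-H. Sheu, R. Tarjan. Dynamic construction of the Lovász Local Lemma. arXiv:2604.20836.
18. J. Kahn. A linear programming perspective on the Frankl–Rödl–Pippenger theorem. *Random Struct. Algorithms*, 1996.
19. P. Keevash. The existence of designs, arXiv:1401.3665; A short proof of the existence of designs, arXiv:2411.18291.
20. R. Moser, G. Tardos. A constructive proof of the general Lovász Local Lemma. *JACM*, 2010.
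21. Y. Sadeh, H. Kaplan. Beyond Vizing chains: improved recourse in dynamic edge coloring. arXiv:2602.09497.
22. A. Sinclair, M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. *Inf. Comput.*, 1989.
23. M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS*, 1995.
24. V. G. Vizing. On an estimate of the chromatic class of a p-graph. *Diskret. Analiz*, 1964.
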